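# Convex entire solutions of Hessian quotient and Gårding equations are quadratic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex entire solution of $\sigma_k(D^2u)/\sigma_l(D^2u)=1$ in $\mathbb R^n$ is a quadratic polynomial, for all $0\le l<k\le n$. No growth or smoothness is assumed. We prove the same for $P(D^2u)=1$, where $P$ is any Gårding–Dirichlet polynomial that involves all the variables. This includes the complex and quaternionic Hessian equations. We also show that strictly convex viscosity solutions of these equations are smooth.

## 1. Introduction

By the theorem of Jörgens, Calabi and Pogorelov, a convex entire solution of $\det D^2u=1$ is a quadratic polynomial. The same question for

$$\frac{\sigma_k(D^2u)}{\sigma_l(D^2u)}=1\quad\text{in }\mathbb R^n,\qquad 0\le l<k\le n,\tag{1.1}$$

has been studied since the work of Bao, Chen, Guan and Ji [1], who treated $l=0$ and $k=n$ under quadratic growth conditions. The best results without a growth condition are the following.

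| Range | Hypothesis | Authors |
|---|---|---|
| $l=0$, $k=2$ | convex; semiconvex | Chang–Yuan [7]; Shankar–Yuan [19] |
| $l=0$, $3\le k\le n-1$ | convex | Zhou–Zhu [23] |
| $k-l\le2$ | admissible, semiconvex | Qiu–Yan–Zhou–Zhu [16] |
| $k=n$ | convex | Cao–Jiang [6] |

These results leave open the range $l\ge1$, $l+3\le k\le n-1$, whose first case is $\sigma_4/\sigma_1$ in $\mathbb R^5$. We settle all cases at once.

**Theorem A.** *Every convex viscosity solution of (1.1) is a quadratic polynomial.*

Let $P$ be a real homogeneous polynomial of degree $k\ge1$ on symmetric matrices, with $P(I)>0$. Let $\Gamma$ be the component of $\{P>0\}$ containing $I$. We call $P$ a *Gårding–Dirichlet polynomial* [12, 13] if $t\mapsto P(M+tI)$ has only real roots for every $M$, and $\Gamma$ contains all positive definite matrices.

**Theorem B.** *Let $P$ be a Gårding–Dirichlet polynomial. All convex viscosity solutions of $P(D^2u)=1$ in $\mathbb R^n$ are quadratic polynomials if and only if the matrix $DP(I)$ is positive definite.*

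Besides the case $P=\sigma_k$, this was known for smooth solutions of the complex Monge–Ampère equation, by Chen, Hu and Sheng [8]. For results that assume growth instead of convexity, see [9, 11, 14]. Theorem B also covers the complex Hessian equations $\sigma_k(u_{i\bar j})=1$, the quaternionic Monge–Ampère and Hessian equations, and the $p$-Monge–Ampère equations $\prod(\lambda_{i_1}+\dots+\lambda_{i_p})=1$. To our knowledge it is new for these families. No symmetry of $P$ is needed.

**Theorem C.** *Consider the equation of Theorem A, or that of Theorem B with $DP(I)>0$. Every strictly convex viscosity solution in a convex domain is smooth and satisfies $D^2u>0$.*

Here "viscosity solution" has its usual meaning. Write the equation as $F(D^2u)=1$, with $F=(\sigma_k/\sigma_l)^{1/(k-l)}$ on the cone $\Gamma$ of $\sigma_k$, or with $F=P^{1/k}$. Then $F$ is concave and continuous on $\overline\Gamma$, and vanishes on $\partial\Gamma$. We require $F(D^2\varphi)\ge1$ when $\varphi$ touches $u$ from above. We require $F(D^2\varphi)\le1$ when $\varphi$ touches $u$ from below and $D^2\varphi\in\Gamma$. Convex $C^2$ solutions are included.

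**Method.** Our starting point is the work of Zhang and Zhou [22]. They prove a constant rank theorem for the real Hessian under an operator that is not orthogonally invariant, using linear coordinates adapted to the operator. They then use it to exclude degeneration along a deformation, following Caffarelli–Friedman [5] and Bian–Guan [2].

We apply this idea also to the Legendre transform, where loss of rank means blow-up of $D^2u$. Our deformation is the family of sections of $u$, normalised in adapted coordinates. Its limits need not be smooth, so we need two forms of the constant rank principle. Lemma 3.2 is the form at regular points. Proposition 4.3 is a weak form: a degenerate limit splits, and is then quadratic by induction on the dimension. Together they lead to a Hessian bound.

We also use the Legendre–Lewy transform, as in [7, 19], and the combination of almost everywhere differentiability with Savin's theorem, as in [20]. Section 5 compares an average of translates of a solution with a multiple of that solution. Related comparisons appear in [10, 14].

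## 2. Tame operators

Let $\mathcal P$ be the cone of positive definite $n\times n$ matrices. We use the operator norm, and write $Q[x]=x^TQx$ and $a\cdot M=\operatorname{tr}(aM)$. For numbers or matrices, $A\sim_NB$ means $N^{-1}B\le A\le NB$. We omit $N$ when it is a controlled constant.

An *operator* is a nondecreasing function $F:\mathcal P\to(0,\infty)$, homogeneous of degree one. Its dual is $F^*(W)=1/F(W^{-1})$. We call $F$ *inverse concave* if $F^*$ is concave.

The map $s(H)=H(I+H)^{-1}$ is an order isomorphism from $\mathcal P$ onto the interior of
$$\mathcal I=\{S:0\le S\le I\}.$$
An eigenvalue $1$ of $S$ stands for an infinite eigenvalue of $H$. Put $f=F\circ s^{-1}$. For $S\in\mathcal I$ and $t>0$, let $H_t(S)$ be obtained by applying $\sigma\mapsto\min\{\sigma/(1-\sigma),t\}$ to the eigenvalues of $S$.

A linear change of variables $x\mapsto Ax$ sends $H$ to $H^A=A^THA$. It sends $F$ to the operator $F^A$ defined by $F^A(H^A)=F(H)$. On $\mathcal I$ it acts by
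$$S^A=A^TSB,\qquad B=\big(A^{-1}(I-S)+A^TS\big)^{-1}.$$
This is the action of $(x,p)\mapsto(A^{-1}x,A^Tp)$ on the planes
$$\mathcal L_S=\{((I-S)y,Sy):y\in\mathbb R^n\}.$$
The inverse $B$ exists because $\langle x,p\rangle\ge0$ on $\mathcal L_S$. The map $S\mapsto S^A$ is smooth near $\mathcal I$, with derivative $Y\mapsto B^TYB$. Hence it preserves order. It also preserves ellipticity, uniformly for $A$ in compact subsets of $GL(n)$.

**Definition 2.1.** An operator $F$ is *tame* if there are a map $G:\mathcal P\to\mathcal P$ and constants $\Lambda=\Lambda(N)$, $N\ge1$, with the following properties.

**(T1)** If $H\le H'$, $F(H)\sim_N1$ and $F(H')\sim_N1$, then $G(H)\sim_\Lambda G(H')$.

**(T2)** If $F(H)\sim_N1$, then in some linear coordinates with $G(H)=I$, the function $f$ extends to the ball of symmetric matrices $|S-s(H)|<1/\Lambda$, with $\|f\|_{C^{3,1}}\le\Lambda$ and $Df\ge\Lambda^{-1}I$.

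Here $G$ transforms by $G^A(H^A)=G(H)^A$, so $F^A$ is tame with the same constants. The dual $F^*$ is also tame, with $G^*(W)=G(W^{-1})^{-1}$ and $f^*(S)=1/f(I-S)$.

**Proposition 2.2.** *The operators $(\sigma_k/\sigma_l)^{1/(k-l)}$, and $P^{1/k}$ with $DP(I)>0$, are tame, concave and inverse concave.*

*Proof. Quotients.* Concavity is classical, and $F^*=(\sigma_{n-l}/\sigma_{n-k})^{1/(k-l)}$ is again a quotient.

Let $\lambda_1\ge\dots\ge\lambda_n>0$ be the eigenvalues of $H$. Then $\sigma_r\sim\lambda_1\cdots\lambda_r$, so $F^{k-l}\sim\lambda_{l+1}\cdots\lambda_k$. Let $G(H)$ have the eigenvectors of $H$ and the eigenvalues
$$g_i=\max\{\lambda_k,\min\{\lambda_i,\lambda_{l+1}\}\}.$$
Then
$$G(H)\sim_2\lambda_kI+(H^{-1}+\lambda_{l+1}^{-1}I)^{-1}.\tag{2.1}$$
In the situation of (T1) we have $\lambda_i\le\lambda_i'$, and hence $\lambda_i\sim\lambda_i'$ for $l<i\le k$. Thus $\det G(H)\sim\det G(H')$, while (2.1) gives $G(H)\le CG(H')$. These two facts imply (T1).

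For (T2), diagonalise $H$ and rescale the axes so that $G(H)=I$. Then $H$ becomes $\operatorname{diag}(\mu_i)$ with $\mu_i=\lambda_i/g_i$. We have $\mu_i\ge1$ for $i\le l$, $\mu_i=1$ for $l<i\le k$, and $\mu_i\le1$ for $i>k$.

For $J\subset\{1,\dots,n\}$, form the matrix whose rows indexed by $J$ are those of $S$ and whose other rows are those of $I-S$. Its determinant $D_J(S)$ equals $\det(I-S)$ times the principal $J$-minor of $s^{-1}(S)$. Therefore
$$f^{k-l}=g_{l+1}\cdots g_k\,\frac{p_k}{p_l},\qquad p_r(S)=\sum_{|J|=r}\frac{\prod_{i\in J}g_i}{g_1\cdots g_r}\,D_J(S).$$
The polynomials $p_r$ have bounded coefficients, and $g_{l+1}\cdots g_k\sim1$. At the base point,
$$p_r\sim\frac{\mu_1\cdots\mu_r}{\prod_i(1+\mu_i)}\sim1\qquad(r=l,k).$$
So $f$ extends with uniform bounds to a ball of uniform radius.

At the base point $Df$ is diagonal, with entries $\mu_i^{-1}(1+\mu_i)^2\lambda_i\,\partial F/\partial\lambda_i$. Let $\sigma_{r;i}$ denote $\sigma_r$ with $\lambda_i$ omitted. Newton's inequalities give $\sigma_{k;i}\sigma_{l-1;i}\le\frac lk\sigma_{k-1;i}\sigma_{l;i}$. Hence
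$$\lambda_i\partial_i\log\frac{\sigma_k}{\sigma_l}
=\lambda_i\frac{\sigma_{k-1;i}\sigma_{l;i}-\sigma_{k;i}\sigma_{l-1;i}}{\sigma_k\sigma_l}
\ge c\min\Big\{1,\frac{\lambda_i}{\lambda_k}\Big\}\min\Big\{1,\frac{\lambda_{l+1}}{\lambda_i}\Big\}.$$
The right side equals $c\min\{\mu_i,\mu_i^{-1}\}$. Thus $Df\ge cI$ at the base point, and (T2) follows.

*Gårding polynomials.* We use these facts from [12, 13]. The function $P^{1/k}$ is concave on $\Gamma$. The polarisation of $P$ is nonnegative on $\overline\Gamma^{\,k}$. For $H\in\Gamma$ one has $P(H+tB)=P(H)\prod(1+t\mu_i)$ with real $\mu_i$, and $B\in\overline\Gamma$ exactly when all $\mu_i\ge0$. In particular,
$$DP(H)\le DP(H')\quad\text{if }H,\ H'-H\in\overline\Gamma.\tag{2.2}$$
So $DP>0$ on $\Gamma$, and we put $G=(DP)^{-1}$.

In (T1), the numbers $\mu_i$ for $B=H'-H$ are nonnegative and bounded. Thus $CH-H'\in\overline\Gamma$, and (2.2) gives $DP(H)\le DP(H')\le C^{k-1}DP(H)$.

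In (T2) we have $DP(H)=I$, so $\operatorname{tr}H=kP(H)\le C$. By concavity $F(I)\le\operatorname{tr}DF(H)\le C$. Positivity of the polarisation then bounds all coefficients of $P$, and (T2) follows.

Finally, simultaneous diagonalisation gives $((1-t)W_0+tW_1)^{-1}=\sum v_iv_i^T/\ell_i(t)$ with positive affine functions $\ell_i$. The value of $P$ on this matrix is a polynomial in the $1/\ell_i$ with nonnegative coefficients, so it is convex in $t$. Hence $\{F^*\ge1\}$ is convex, and $F^*$ is concave by homogeneity. ∎

From now on all operators are tame. Put
$$\mathcal G_N=\overline{\{s(H):F(H)\sim_N1,\ G(H)\sim_NI\}}\subset\mathcal I.$$
A matrix is *good* if it lies in some $\mathcal G_N$. All interior points of $\mathcal I$ are good.

**Lemma 2.3.**

(a) *Let $T\le S$ and $S_j\to S$ in $\mathcal I$. There are $T_j\to T$ in $\mathcal I$ with $T_j\le S_j$, and with $T_j$ interior whenever $S_j$ is. The same holds with the inequalities reversed.*

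(b) *Let $T\in\mathcal G_N$. Then $f$ extends to the ball $B(T,1/N')$ with $\|f\|_{C^{3,1}}\le N'$ and $Df\ge I/N'$. Every $H\in\mathcal P$ with $s(H)$ in this ball has $F(H)\sim_{N'}1$ and $G(H)\sim_{N'}I$. Here $N'$ depends only on $N$, $n$ and $\Lambda(\cdot)$.*

*Proof.* (a) Write $T=S^{1/2}CS^{1/2}$ with $0\le C\le I$. Take $T_j=S_j^{1/2}C_jS_j^{1/2}$, where $0<C_j\le I$ and $C_j\to C$. For the reversed inequalities use $S\mapsto I-S$.

(b) The extension comes from (T2) and a bounded change of variables. If $S,S'$ are interior and $|S-S'|\le\varepsilon$, then
$$S\ \ge\ (1-\varepsilon)S\ \le\ (1-\varepsilon)S'+\varepsilon I\ \ge\ S'.$$
Take $S$ close to $T$ in the set whose closure is $\mathcal G_N$. For small $\varepsilon$ we have $f\sim_{2N}1$ at all four matrices. Apply (T1) three times. ∎

Thus the good set is open in $\mathcal I$, and $f$ extends continuously to it. Define $\Sigma(F)$ to be the set of $S\in\mathcal I$ such that
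$$f(T)\le1\ \text{ for all good }T\le S,\qquad f(T)\ge1\ \text{ for all good }T\ge S.$$
By Lemma 2.3 this set is compact. We have $f=1$ at its good points. Also $\Sigma(F^A)=\Sigma(F)^A$ and $\Sigma(F^*)=I-\Sigma(F)$.

**Lemma 2.4.** *Suppose $F(I)\sim_N1$ and $G(I)\sim_NI$. If $S\in\Sigma(F)$ and $F(H_t(S)+I)\le N$ for all $t$, then $S\in\mathcal G_{N'}$, with $N'$ depending only on $N$ and $\Lambda(\cdot)$.*

*Proof.* Write $H_t=H_t(S)$ and let $0<\delta\le1$. By (T1),
$$G(H_t+\delta I)\sim G(H_t+I)\sim G(I),\tag{2.3}$$
with constants depending on $\delta$ but not on $t$. So $T_\delta=\lim_{t\to\infty}s(H_t+\delta I)$ is good. Since $T_\delta\ge S$, we get $f(T_\delta)\ge1$. Hence $F(H_t+\delta I)\ge1/2$ for large $t$. For these $t$, (2.3) holds with constants independent of $\delta$. Let $t\to\infty$, and then $\delta\to0$. ∎

Sequences $F_j$ will always have common constants $\Lambda(\cdot)$. A matrix $T$ is *uniformly good* if, for some $N$, it lies in $\mathcal G_N(F_j)$ for all large $j$.

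## 3. Weak solutions and the constant rank lemma

Let $u:\mathbb R^n\to(-\infty,\infty]$ be closed, proper and convex. Its Moreau envelope is
$$w(y)=\min_x\{u(x)+\tfrac12|x-y|^2\}.$$
We write $w_j,\bar w,\dots$ for the envelopes of $u_j,\bar u,\dots$. We use the following standard facts; see [17].

**(M1)** The envelopes are exactly the $C^{1,1}$ functions with $0\le D^2w\le I$, and $u(x)=\sup_y\{w(y)-\frac12|x-y|^2\}$. The minimum defining $w$ is attained at $\pi(y)=y-Dw(y)$. The map $y\mapsto(\pi(y),Dw(y))$ is a bi-Lipschitz parametrisation of the graph of $\partial u$, with tangent planes $\mathcal L_{D^2w}$. The Legendre transform $u^*$ has envelope $\frac12|y|^2-w$.

**(M2)** Let $H>-I$. A quadratic with Hessian $H$ touches $u$ at $x$ with slope $p$ if and only if a quadratic with Hessian $s(H)$ touches $w$ at $x+p$ with slope $p$, from the same side. Touching is always meant locally. This follows from the two formulas relating $u$ and $w$.

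**(M3)** Locally uniform convergence of $w_j$ is equivalent to epi-convergence of $u_j$. It implies that $\pi_j\to\pi$ locally uniformly, and that $u_j\to u$ locally uniformly in $\operatorname{int}\operatorname{dom}u$.

We call $u$, or $w$, a *solution* in an open set $O$ if $D^2w(y)\in\Sigma(F)$ for almost every $y\in O$. It is *complete* if $O=\mathbb R^n$. It is a solution *on $\{u<R\}$* if $O=\{u\circ\pi<R\}$; this set is open because $u\circ\pi=w-\frac12|Dw|^2$. A point $y\in O$ is *regular* if $w$ is $C^2$ near $y$ and $D^2w(y)$ is good.

By (M1), these notions are preserved by translations, by adding affine functions, and by the rescaling $h^{-1}u(\sqrt h\,x)$. They are also preserved by linear changes of variables and by the Legendre transform, with $F$ replaced by $F^A$ and $F^*$.

By Bony's maximum principle, a solution has the following property with $\Sigma=\Sigma(F)$.

**(V)** If $\varphi\in C^2$ touches $w$ from below (above), then at that point $D^2\varphi\le S$ (respectively $D^2\varphi\ge S$) for some $S\in\Sigma$.

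Conversely, (V) with $\Sigma=\Sigma(F)$ gives $D^2w\in\Sigma(F)$ wherever $w$ has a second order expansion. Indeed, a matrix lying between two elements of $\Sigma(F)$ belongs to $\Sigma(F)$. If $w_j$ satisfies (V) with $\Sigma_j$, then a locally uniform limit satisfies (V) with the set of cluster points of sequences $S_j\in\Sigma_j$.

We use Savin's theorem [18] in the following form. Let $\Phi$ be continuous and nondecreasing on symmetric matrices, with $\Phi(0)=0$. Suppose it is uniformly elliptic and $C^2$ on a ball about $0$. Given $\eta>0$ and $\alpha\in(0,1)$, every viscosity solution of $\Phi(D^2v)=0$ in $B_1$ with $\|v\|_\infty\le c$ satisfies $\|v\|_{C^{2,\alpha}(B_{1/2})}\le\eta$. The constant $c>0$ depends only on $n$, $\eta$, $\alpha$, that ball, and the bounds for $\Phi$ on it.

**Lemma 3.1.** *Let $w_j$ be solutions for $F_j$ in a ball, converging uniformly to $w$. Let $T$ be uniformly good, with $f_j(T)\to1$.*

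(a) *Suppose $w$ has a second order expansion at $y_0$ with Hessian $T$. For each $\eta>0$ there is a neighbourhood of $y_0$ in which, for all large $j$, $w_j$ is $C^{2,\alpha}$ and $|D^2w_j-T|\le\eta$.*

(b) *Suppose $q$ is a quadratic with Hessian $T$, and $w-q$ has one sign and vanishes at an interior point. Then $w=q$.*

*Proof.* Let $B=B(T,r)$, $r\le1$, be the ball of Lemma 2.3(b). We claim that there is $\rho\in(0,r)$ such that, for large $j$,
$$|M-T|\le\rho,\quad S\in\Sigma(F_j),\quad M\le S\ \text{ or }\ M\ge S\quad\Longrightarrow\quad S\in B.$$
If not, a subsequence $S_j\in\Sigma(F_j)$ converges to some $S\ne T$ with, say, $S\ge T$. Put $T'=T+\frac r2(S-T)$. Lemma 2.3 gives good matrices $T_j'\le S_j$ with $T'_j\to T'$. Then
$$1\ge f_j(T_j')\ge f_j(T)+c\operatorname{tr}(T'-T)-o(1),$$
a contradiction.

Consequently $M\le S$ implies $f_j(M)\le f_j(S)=1$, and $M\ge S$ implies $f_j(M)\ge1$. Define $\phi_j=0$ on $\Sigma(F_j)$ and $\phi_j=f_j-1$ on $B(T,\rho/2)$. On the union of these sets,
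$$\phi_j(M)-\phi_j(M')\le C\lambda_{\max}(M-M')_+.$$
When one matrix lies in each set, this follows by shifting the one in the ball by a multiple of $I$ until the two are ordered. Thus
$$\Phi_j(M)=\inf_{M'}\{\phi_j(M')+C\lambda_{\max}(M-M')_+\}$$
is a nondecreasing, uniformly Lipschitz extension of $\phi_j$. By (V), $w_j$ is a viscosity solution of $\Phi_j(D^2w_j)=0$.

For (a), choose $t_j\to0$ with $f_j(T+t_jI)=1$. Subtract from $w_j$ the Taylor polynomial of $w$ and the term $\frac{t_j}2|y-y_0|^2$. Rescale a small ball about $y_0$ to $B_1$, and apply Savin's theorem.

For (b), let $\Phi$ be a subsequential limit of $\Phi_j$. Then $\Phi(D^2w)=0$, $\Phi(T)=0$, and $\Phi$ is uniformly elliptic near $T$. Hopf's proof of the strong maximum principle applies, since its barrier can be taken arbitrarily $C^2$-close to $q$. ∎

In particular, a point where a solution has a second order expansion with good Hessian is regular. By Schauder theory, $w$ is $C^4$ on the regular set.

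The next lemma is the constant rank theorem we need. Its hypothesis is the inverse convexity condition of [2]. The use of eigenvalues as supersolutions follows [3, 21].

**Lemma 3.2.** *Let $w$ be a solution.*

(a) *If $F$ is inverse concave, then the set of regular points with $\det D^2w=0$ is open. Moreover $D^2w>0$ on every compact fibre $\{Dw=p\}$ that consists of regular points.*

(b) *If $F$ is concave, then $D^2w<I$ on every compact fibre $\{\pi=x\}$ that consists of regular points.*

*Proof.* Part (b) is (a) applied to $u^*$. For (a), the function $B\mapsto f(B^{-1})=1/F^*(B-I)$ is convex on $\{B>I\}$. That is,
$$D^2f(S)(Y,Y)+2Df(S)\cdot YS^{-1}Y\ge0\qquad(0<S<I).\tag{3.1}$$

Work in a small ball of regular points. Put $a=Df(D^2w)$ and $L=a\cdot D^2$, and let $\kappa\ge0$ be the least eigenvalue of $D^2w$. Suppose $\varphi$ touches $\kappa$ from below at $y_0$. Let $e_i$ be an orthonormal eigenbasis of $S=D^2w(y_0)$, with eigenvalues $\kappa_1=\dots=\kappa_r<\kappa_{r+1}\le\cdots$. Let $Y=D^2(\partial_{e_1}w)(y_0)$.

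The matrix $D^2w-\varphi I$ is nonnegative, and its upper $r\times r$ block vanishes at $y_0$. So the first derivatives of this block vanish there, which gives $Ye_i=\delta_{1i}D\varphi$ for $i\le r$. Put
$$\xi(y)=e_1-\sum_{i>r}\frac{\langle Ye_i,y-y_0\rangle}{\kappa_i-\kappa_1}\,e_i.$$
The function $(D^2w-\varphi I)[\xi]$ has a minimum at $y_0$. Apply $L$ to it, and use the twice differentiated equation and $\kappa_1\ge0$. This gives
$$L\varphi\le-D^2f(S)(Y,Y)-2\sum_{i>r}\frac{a[Ye_i]}{\kappa_i}.$$
For small $\delta>0$, inequality (3.1) at $(S+\delta I)/(1+2\delta)$ gives
$$-D^2f(S)(Y,Y)\le C\delta+2\sum_i\frac{1+C\delta}{\kappa_i+\delta}\,a[Ye_i].$$
For $i>r$ we have $\frac{1+C\delta}{\kappa_i+\delta}\le\frac1{\kappa_i}+C^2\delta$. Therefore $L\varphi\le C\delta+C|D\varphi|^2/\delta$. Since $D\varphi=Ye_1$ is bounded, optimising in $\delta$ gives
$$L\varphi\le C|D\varphi|.$$
By the strong minimum principle for viscosity supersolutions, $\{\kappa=0\}$ is open.

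A fibre $\{Dw=p\}$ is convex, hence connected. If it consists of regular points and $\kappa$ vanishes somewhere on it, then $\det D^2w=0$ on a neighbourhood $O'$ of it. If it is also compact, then $Dw(O')$ contains a neighbourhood of $p$. This contradicts Sard's theorem. ∎

Next we show that tameness survives the removal of zero and infinite eigenvalues.

**Lemma 3.3.** *Let $T$ be uniformly good for $F_j$. Decompose $\mathbb R^n=X_+\oplus X\oplus X_-$ orthogonally, where $X_+=\ker(I-T)$ and $X_-=\ker T$. For a matrix $S$ on $X$ put $\widehat S=\operatorname{diag}(I,S,0)$.*

*Then $X\ne0$. After passing to a subsequence, there is a tame operator $\bar F$ on $X$, concave or inverse concave if all $F_j$ are, with these properties.*

(a) *If $S$ is good for $\bar F$, then $\widehat S$ is uniformly good and $f_j(\widehat S)\to\bar f(S)$.*

(b) *Let $w$ be a limit of solutions $w_j$ for $F_j$ in balls exhausting $\mathbb R^n$. If a locally uniform limit of translates of $w$ has the form $\frac12|y_+|^2+\bar w(y_X)$, then $\bar w$ is a complete solution for $\bar F$.*

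*If $X=\mathbb R^n$, then $F_j\to\bar F$ locally uniformly on $\mathcal P$.*

*Proof. The operator.* For $H>0$ on $X$ put $\iota_jH=\operatorname{diag}(jI,H,j^{-1}I)$. Write $T=\widehat{s(H_0)}$. Lemma 2.3(b) gives $F_j(\iota_jH_0)\sim1$ and $G_j(\iota_jH_0)\sim I$ for large $j$. By (T1) the same holds for each $H$, with constants depending on $H$. So $\widehat{s(H)}$ is uniformly good, and the $f_j$ are uniformly Lipschitz near it.

The matrices $s(t\,\iota_jH)$ and $s(\iota_j(tH))$ have the same limit. Hence
$$tF_j(\iota_jH)-F_j(\iota_j(tH))\to0\qquad(t>0).$$
For $t=2$ this excludes $X=0$. The functions $F_j\circ\iota_j$ are locally equicontinuous, so a subsequence converges to an operator $\bar F$. Concavity and inverse concavity pass to $\bar F$, because $\iota_jH$ is affine in $H$ and $(\iota_jH)^{-1}$ is affine in $H^{-1}$. Statement (a) holds for interior $S$.

*Tameness.* Pass to a subsequence such that $G_j(\iota_jH')$ converges for all $H'$ in a countable dense set. For each $H$ choose such an $H'$ with $H\le H'\le2H$, and call the limit $G_\infty(H)$. If $\bar F(H)\sim_N1$, then (T1) gives
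$$G_j(\iota_jH)\sim_{C(N)}G_\infty(H)\quad\text{for large }j.\tag{3.2}$$
Define
$$\bar G(H)[x]=\min_{z\in X_-}G_\infty(H)[x+z],\qquad x\in X.$$
Property (T1) for $\bar G$ follows from (3.2).

For (T2), fix $H$ with $\bar F(H)\sim_N1$. Gram–Schmidt gives a matrix $A$ that preserves $X_-$ and $X\oplus X_-$ and satisfies $G_\infty(H)^A=I$. Its middle block $\bar A$ satisfies $\bar G(H)^{\bar A}=I$. The action on the planes $\mathcal L_{\widehat S}$ shows that $(\widehat S)^A=\widehat{S^{\bar A}}$ for every $S$.

By (3.2) and Lemma 2.3(b), the functions $f_j^A$ extend to a ball about $(\widehat{s(H)})^A$, with radius and bounds depending only on $N$. Restrict a subsequential limit of these extensions to matrices of the form $\widehat S$. This is the extension of $\bar f^{\bar A}$ required in (T2).

*Proof of (a).* Let $S\in\mathcal G_N(\bar F)$. Choose $H$ with $\bar F(H)\sim_N1$, $\bar G(H)\sim_NI$ and $s(H)$ close to $S$. The corresponding matrices $\bar A^{\pm1}$ are bounded in terms of $N$. So we can arrange that $(\widehat S)^A$ lies in the ball just described. It is then uniformly good for $F_j^A$. As $A$ is fixed, $\widehat S$ is uniformly good for $F_j$. The convergence follows from the interior case and the uniform Lipschitz bound.

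*Proof of (b).* The given function satisfies (V) with the set of cluster points of $\Sigma(F_j)$. Let $S$ be the Hessian of $\bar w$ at a point of second order expansion, and let $S'\le S$ be good. Then $\widehat{S'}\le\widehat S\le\lim S_j$ along a subsequence, with $S_j\in\Sigma(F_j)$. Lemma 2.3 and (a) give $\bar f(S')\le1$. The opposite inequality for $S'\ge S$ is proved in the same way. ∎

## 4. Degenerate limits split

Theorems A–C will follow from the next statement.

**Theorem 4.1.** *Let $F$ be a tame operator on $\mathbb R^n$ that is concave or inverse concave. Let $u$ be a complete solution such that $\operatorname{dom}u$ and $\operatorname{dom}u^*$ have nonempty interior. Then $u$ is a quadratic polynomial with positive definite Hessian.*

We argue by induction on $n$. In Sections 4 and 5, all operators are concave or inverse concave, and Theorem 4.1 is assumed in dimensions $1,\dots,n-1$. For $n=1$ nothing is assumed.

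We start with a comparison. Suppose $u\ge0=u(0)$ is a solution on $\{u<R\}$ with $R>1$, and $K=\{u\le1\}$ is bounded. Then
$$Q\in\mathcal P,\quad Q[x]\le1\text{ on }K\quad\Longrightarrow\quad F(Q)\le1.\tag{4.1}$$
Indeed, the minimum of $u-\frac12Q[\cdot]$ over $K$ is at most $0$, while this function is positive just outside $K$. So it is a local minimum, and (M2) and (V) apply.

**Lemma 4.2.** *Let $u\ge0=u(0)$ be a complete solution on $\mathbb R^m$, $m\le n$, with bounded sublevel sets. If $V=\operatorname{span}\operatorname{dom}u$ has dimension less than $n$, then $w$ is a quadratic with good Hessian.*

*Proof.* If $V=\mathbb R^m$, use the induction hypothesis. Otherwise let $\Pi$ be the orthogonal projection onto $V^\perp$. For small $\varepsilon>0$, (4.1) gives
$$F(\varepsilon I)\le F(\varepsilon I+t\Pi)\le1\quad\text{for all }t>0.$$
By (T1), $T=\lim_{t\to\infty}s(\varepsilon I+t\Pi)$ is good. Also $w=\frac12|\Pi y|^2+\bar w(y_V)$, where $\bar u=u|_V$. Apply Lemma 3.3 to the constant sequence, and then the induction hypothesis to $\bar u$. ∎

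Suppose now that $K$ is a convex body. John's ellipsoid gives $Q\in\mathcal P$ and $c\in K$ with
$$\{Q[x-c]\le1\}\subset K\subset\{Q[x]\le4n^2\}.$$
We call $Q$ the *John form* of $u$. The function $u-2Q[x-c]$ has a local maximum inside the first ellipsoid. Together with (4.1), this gives
$$\tfrac14\le F(Q)\le4n^2.\tag{4.2}$$

A *normalised sequence* consists of solutions $u_j\ge0=u_j(0)$ for $F_j$ on $\{u_j<R_j\}$, with $R_j\to\infty$, whose John forms satisfy $G_j(Q_j)=I$. Since $0\le u_j\circ\pi_j\le w_j\le\frac12|y|^2$, the $w_j$ are precompact and are solutions in balls exhausting $\mathbb R^n$.

The sequence is *flat* if a subsequence of $w_j$ converges to a quadratic whose Hessian $T$ is uniformly good and satisfies $f_j(T)\to1$. In that case Lemma 3.1(a) gives $D^2w_j\to T$ locally uniformly along the subsequence. In particular, $0$ is a regular point of these $w_j$ for large $j$.

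**Proposition 4.3.** *Suppose a normalised sequence in $\mathbb R^n$ is not flat. Then $Q_j\sim I$. Every subsequential limit $u$ is a complete solution for a tame limit of the $F_j$, has bounded sublevel sets, and satisfies*
$$\{u=0\}\subset\operatorname{int}\operatorname{dom}u.$$

*Proof.* Pass to any subsequence with $w_j\to w$ and $s(Q_j)\to T$. By (4.2) and Lemma 2.3(b), $T$ is uniformly good. Decompose $\mathbb R^n=X_+\oplus X\oplus X_-$ as in Lemma 3.3.

Convexity gives $u_j(x)\ge\frac1{2n}Q_j[x]^{1/2}-1$. Hence $u=\infty$ off $X\oplus X_-$, and $u\ge c|x_X|-1$. Therefore
$$w=\tfrac12|y_+|^2+w'(y_X,y_-),\qquad w'\ge c|y_X|-C,\qquad w\ge0=w(0).\tag{4.3}$$

*Step 1: $X=\mathbb R^n$.* Suppose not. If $X_-\ne0$, the diameters of the sets $\{u_j\le1\}$ tend to infinity. Then $w$ is bounded on a ray from the origin, and so vanishes on that ray.

If $w$ vanishes on a ray $\mathbb R_+e$, then $e\in X_-$ and $w(y+te)$ is nonincreasing in $t$. Its limit as $t\to\infty$ lies below $w$, satisfies (4.3), and is invariant in the direction $e$. It keeps every translation invariance of $w$. Repeating this at most $n$ times, we obtain a limit $\tilde w\le w$ of translates of $w$, of the form
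$$\tilde w=\tfrac12|y_+|^2+\bar w(y_{X'}),\qquad X'=(X\oplus X_-)\ominus Z.$$
Here $Z\subset X_-$ is a subspace, and $\bar w\ge0=\bar w(0)$ has bounded sublevel sets. If $X_-\ne0$ then $Z\ne0$. So in all cases $\dim X'<n$.

Add to $T$ a small positive multiple of the projection onto $X_-\ominus Z$. The result is uniformly good, and its middle space is $X'$. By Lemma 3.3(b), $\bar w$ is a complete solution on $X'$. By Lemmas 4.2 and 3.3(a), $\tilde w$ is a quadratic with uniformly good Hessian $T'$, and $f_j(T')\to1$.

Now $w\ge\tilde w$, with equality at $0$. Lemma 3.1(b) gives $w=\tilde w$. So the sequence is flat, a contradiction.

Thus $Q_j\sim I$. By Lemma 3.3, $u$ is a complete solution for a limit operator. Its sublevel sets are bounded.

*Step 2.* Suppose $u(e)=0$ and $e\notin\operatorname{int}\operatorname{dom}u$. Choose $\nu\ne0$ with $\langle\nu,x-e\rangle\le0$ on $\operatorname{dom}u$. As $t\to\infty$, the complete solutions $u-t\langle\nu,x-e\rangle$ increase to a complete solution $\tilde u$. It equals $u$ on the hyperplane $e+\nu^\perp$ and is infinite elsewhere.

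By Lemma 4.2, applied after a translation, $\tilde w$ is a quadratic with good Hessian. We have $w\le\tilde w$, with equality at $e$. Lemmas 3.3(a) and 3.1(b) again show that the sequence is flat, a contradiction. ∎

Let $u\ge0=u(0)$ have sections $K_h=\{u\le h\}$ that are convex bodies. Define
$$u_h(x)=h^{-1}u(\sqrt h\,A_hx),\qquad F_h=F^{A_h},$$
where $A_h$ is chosen so that the John form $Q_h$ of $u_h$ satisfies $G^{A_h}(Q_h)=I$.

**Lemma 4.4.** *Let $u$ be a complete solution of this kind.*

(a) *Let $h_j>1$, and suppose $D^2w_{h_j}(0)\in\mathcal G_N(F_{h_j})$ for a fixed $N$. Suppose that, for each $R$, $w_{h_j}$ is eventually $C^2$ on $\{|y|<R/\sqrt{h_j}\}$, and the oscillation of $D^2w_{h_j}$ there tends to $0$. Then $u$ is quadratic. In particular, $u$ is quadratic if some sequence $u_{h_j}$ with $h_j>1$ is flat.*

(b) *Let $h_0\ge0$, and suppose no sequence $u_{h_j}$ with $h_j>h_0$ is flat. Then there is $\delta\in(0,1)$ such that, for all $h>h_0$,*
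$$Q_h\sim_{1/\delta}I,\qquad B_\delta\subset\{u_h\le1\}\subset B_{1/\delta},\qquad(1+\delta)K_h\subset K_{h/\delta}.\tag{4.4}$$

*Proof.* (a) The matrix $S=D^2w(0)$ is good, and $S^{A_{h_j}}\in\mathcal G_N(F_{h_j})$. For each $j$ take $H$ with $s(H)$ close enough to $S$. Lemma 2.3(b) gives $G(H)\sim I$ and $G(H)^{A_{h_j}}\sim I$, with constants independent of $j$. So the matrices $A_{h_j}^{\pm1}$ are bounded.

A fixed point of the graph of $\partial u$ is therefore sent to a point of size $O(h_j^{-1/2})$. By the oscillation hypothesis, the tangent plane at the fixed point equals the tangent plane at the origin. So the graph is a plane. As the sections are convex bodies, $u$ is a quadratic with positive definite Hessian.

(b) The first two assertions follow from Proposition 4.3 and (M3), by compactness. Suppose the last one fails for $\delta_j\to0$ at heights $h_j$. Normalise at the heights $h_j/\sqrt{\delta_j}$. This gives a normalised sequence $u_j$ and bounded points $e_j$ with
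$$u_j(e_j)\le\delta_j^{1/2},\qquad u_j((1+\delta_j)e_j)>\delta_j^{-1/2}.$$
A limit point of $e_j$ is a zero of the limit function. By (M3) it is not interior to the domain. This contradicts Proposition 4.3. ∎

We now combine the two forms of the constant rank principle.

**Lemma 4.5.** *Let $F$ be concave, and let $u$ be a finite complete solution with bounded sublevel sets. Then $D^2w<I$ at every regular point.*

*Proof.* Let $y$ be regular and $x=\pi(y)$. The fibre $\{\pi=x\}=x+\partial u(x)$ is compact. By Lemma 3.2(b), it suffices to show that all its points are regular.

Suppose $x+p$ is not regular. Translate and subtract an affine function so that $x=p=0$ and $u(0)=0$. Then $u^*\ge0=u^*(0)$ is a complete solution for $F^*$. Its sections are bounded because $u$ is finite. They have interior points because $\operatorname{dom}u^*$ does.

The origin is not regular, so no normalised sequence of rescalings of $u^*$ is flat. Apply (4.4) to $u^*$ and let $h\to0$. The bounded set $\{u^*=0\}=\partial u(0)$ then contains its dilate by $1+\delta$, so it equals $\{0\}$. Thus the fibre is a single non-regular point. But it contains a regular point, a contradiction. ∎

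## 5. The Hessian bound

We now prove Theorem 4.1 in dimension $n$. Passing to $u^*$ if necessary, assume that $F$ is concave. Choose a point of the graph of $\partial u$ whose slope lies in $\operatorname{int}\operatorname{dom}u^*$, and move it to the origin. Then $u\ge0=u(0)$, and the sections are convex bodies.

Suppose that $u$ is not quadratic. By Lemma 4.4, (4.4) holds for $h>1$. So the functions $u_h$, $h>1$, are finite, and are uniformly bounded and uniformly Lipschitz on each compact set. By (4.2) and (T1), we also have $F_h(I)\sim1$ and $G^{A_h}(I)\sim I$.

Write
$$\Delta_ev(x)=\tfrac12\big(v(x+e)+v(x-e)\big)-v(x).$$

**Proposition 5.1.** *For each $\theta\in(0,\frac12)$ there is $C_\theta$ such that, for all $h>1$ and $|e|\le1$,*
$$\sup_{\{u_h\le\theta\}}\Delta_eu_h\le4\theta\sup_{\{u_h\le1\}}\Delta_eu_h+C_\theta|e|^2.$$

*Proof.* Suppose not. Then there are $u_j=u_{h_j}$, vectors $e_j$, and points $x_j$ with $u_j(x_j)\le\theta$, such that
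$$\psi_j(x_j)>4\theta m_j+j|e_j|^2,\qquad\text{where }\psi_j=\Delta_{e_j}u_j,\quad m_j=\sup_{\{u_j\le1\}}\psi_j.$$
Since $j|e_j|^2<m_j\le C|e_j|$, the numbers $\tau=\tau_j=2m_j$ satisfy
$$\tau\to0,\qquad|e_j|^2=o(\tau).$$
By Proposition 4.3 we may assume that $u_j\to u_\infty$ and $F_j\to F_\infty$. The limit satisfies the hypotheses of Lemma 4.5.

*Step 1: contact sets.* Let
$$U_j=(1-\tau)(u_j+\psi_j).$$
This is a convex function; let $W_j$ be its envelope. Put
$$d_j=\frac{U_j-u_j}\tau=\frac{1-\tau}\tau\psi_j-u_j,\qquad g_j=\frac{W_j-w_j}\tau.$$
We have $d_j\le\frac12-u_j$ on $\{u_j\le1\}$, and $d_j(x_j)\ge\theta/2$ for large $j$. The definition of the envelope gives
$$g_j\le d_j\circ\pi_j,\qquad g_j(y_j)\ge d_j(x_j)\quad\text{for }y_j\in x_j+\partial U_j(x_j).$$

Let $D$ be the compact set $\{u_\infty\circ\pi_\infty\le\frac34\}$. Both $u_j$ and $U_j$ converge to $u_\infty$. By (M3), for large $j$ we have $y_j\in D$ and $g_j<0$ on $\partial D$.

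Fix $\varepsilon>0$ such that $\frac\varepsilon2|y-b|^2\le\theta/4$ for $y\in D$ and $|b|\le1$. Let $E_j$ be the compact set of points at which $g_j+\frac\varepsilon2|y-b|^2$ attains its maximum over $D$, for some $|b|\le1$. On $E_j$ we have $g_j\ge\theta/4$. Hence $E_j\subset\operatorname{int}D$, and
$$\psi_j(\pi_j(y))\ge\theta\tau/4\qquad(y\in E_j).\tag{5.1}$$

*Step 2: Hessians on $E_j$.* Let $a=DF_j(H)$ for any $H\in\mathcal P$. Concavity and homogeneity give $F_j(M)\le a\cdot M$ on $\mathcal P$, with equality at $H$. By (M2) and (V), $a\cdot D^2u_j\ge1$ almost everywhere. The singular part of $D^2u_j$ is nonnegative, so this also holds in distributions. Therefore
$$a\cdot D^2U_j\ge1-\tau\tag{5.2}$$
in distributions, and hence in the viscosity sense.

Let $y\in E_j$ be a point where $w_j$ and $W_j$ have second order expansions. Put $S=D^2w_j(y)\in\Sigma(F_j)$. By maximality,
$$D^2W_j(y)\le S-\varepsilon\tau I.$$
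Thus $D^2W_j(y)=s(M)$ for a finite matrix $M\ge0$. By (M2) and (5.2), $a\cdot M\ge1-\tau$ for every $a$ as above.

Put $M'=M+\frac{\varepsilon\tau}2I$ and $H_t=H_t(S)$. For large $t$ we have $H_t\ge M'$. Also $F_j(H_t)\le1$, since $s(H_t)\le S$. With $a=DF_j(H_t)$ we obtain
$$1\ge a\cdot H_t\ge1-\tau+\tfrac{\varepsilon\tau}2\operatorname{tr}a.$$
So $\operatorname{tr}a\le2/\varepsilon$, and therefore
$$F_j(H_t(S)+I)\le1+2/\varepsilon.\tag{5.3}$$
By monotonicity, (5.3) holds for all $t>0$.

Every $H$ with $M'\le H\le H_t$ satisfies $1-\tau\le F_j(H)\le1$. By (5.3) and (T1),
$$G_j(H)\sim G_j(H_t+I)\sim G_j(I)\sim I.$$
So $Df_j\ge cI$ along the segment from $s(M')$ to $s(H_t)$, with $c$ independent of $j$, $y$ and $t$. Integrating along it gives $c\operatorname{tr}(s(H_t)-s(M'))\le\tau$. Let $t\to\infty$. We obtain $0\le S-s(M)\le C\tau I$, that is,
$$|D^2g_j|\le C\quad\text{almost everywhere on }E_j.$$
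The Lipschitz map $y\mapsto y+\varepsilon^{-1}Dg_j(y)$ sends $E_j$ onto $\overline B_1$. The area formula now gives $|E_j|\ge c>0$.

*Step 3: a regular contact point.* For almost every $y$, let $\Pi(y)$ be the orthogonal projection onto $\ker(I-D^2w_\infty(y))$. Since $D^2w_j\to D^2w_\infty$ weakly-$*$,
$$\int_D\Pi\cdot(I-D^2w_j)\,dy\to0.$$
The integrand is nonnegative. So it tends to zero almost everywhere along a subsequence.

The points lying in infinitely many $E_j$ form a set of positive measure. Choose such a point $y$ at which the integrand tends to zero and $w_\infty$ and all $w_j,W_j$ have second order expansions. Pass to a subsequence with $y\in E_j$ and $D^2w_j(y)\to T$. Then $T\Pi=\Pi$, where $\Pi=\Pi(y)$, so $H_t(T)\ge t\Pi$. By (5.3),
$$F_\infty(I+t\Pi)\le1+2/\varepsilon\quad\text{for all }t.$$

Let $S_\infty=D^2w_\infty(y)$. Then $H_t(S_\infty)+I\le C(I+t\Pi)$, with $C$ independent of $t$. By Lemma 2.4, $S_\infty$ is good, so $y$ is a regular point of $w_\infty$. By Lemma 4.5, $S_\infty<I$.

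By Lemmas 3.3(a) and 3.1(a), there is a fixed ball about $y$ on which $w_j$ is $C^2$ and $D^2w_j\le(1-c)I$, for large $j$. Its image under $\pi_j$ contains a ball of fixed radius about $\pi_j(y)$. On that ball $D^2u_j\le c^{-1}I$. Hence
$$\psi_j(\pi_j(y))\le C|e_j|^2=o(\tau).$$
This contradicts (5.1). ∎

*End of the proof of Theorem 4.1.* Fix a vector $e$, and put
$$\mu(h)=h^{-1}\sup_{K_h}\Delta_eu,\qquad\rho(h)=|h^{-1/2}A_h^{-1}e|.$$
By (4.4), $\rho(h)$ is comparable to the Minkowski functional of $K_h$ at $e$. So there is $\theta\in(0,\frac12)$, independent of $e$, with
$$\rho(h/\theta)\le\rho(h)/8\qquad(h>1).$$
If $\rho(h)\le1$, Proposition 5.1 and the uniform Lipschitz bound give
$$\mu(h)\le4\mu(h/\theta)+C\rho(h)^2,\qquad\mu(h)\le C\rho(h).$$
Iterating $i$ times,
$$\mu(h)\le C\,4^i8^{-i}+C\rho(h)^2\sum_{r<i}4^r64^{-r}.$$
Let $i\to\infty$. Then $\mu(h)\le C\rho(h)^2$. Since $e$ is arbitrary,
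$$0\le D^2u_h\le C_0I\quad\text{in }B_\delta,\qquad h>1.$$

By Lemma 2.4, $s(D^2u_h)\in\mathcal G_N(F_h)$ with a fixed $N$, and $f_h(s(D^2u_h))=1$. This holds wherever $u_h$ has a second order expansion in $B_\delta$. By (T1) and (T2), the matrices in
$$\mathcal A_h=\{DF_h(H):0<H\le(C_0+1)I,\ F_h(H)\ge1\}$$
are uniformly elliptic. Moreover,
$$\inf_{a\in\mathcal A_h}a\cdot D^2u_h=1\quad\text{almost everywhere in }B_\delta.$$
The inequality $\ge$ was shown in Step 2. For $\le$, take $H=D^2u_h+\eta I$ and let $\eta\to0$.

As $u_h\in C^{1,1}$, this concave equation holds in the viscosity sense. The Evans–Krylov theorem [4, Chapter 6] bounds $u_h$ in $C^{2,\alpha}(B_{\delta/2})$, uniformly in $h$. Lemma 4.4(a), with $h_j\to\infty$, now shows that $u$ is quadratic. This contradiction completes the induction. ∎

## 6. Proofs of Theorems A, B and C

Let $F$ be one of the operators of Proposition 2.2.

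**Viscosity solutions are solutions.** Let $u$ be a convex viscosity solution. If it is not entire, restrict it to a closed ball and set it equal to $+\infty$ outside. Suppose $\pi(y)$ is interior to the domain and $w$ has a second order expansion at $y$, with Hessian $S$. We show that $S\in\Sigma(F)$.

By (M2), $u$ is touched from below by quadratics with Hessians $H_t(S)-\eta I$, $0<\eta<1$. Hence $F(H_t(S))\le1$. So $S$ is a limit of matrices $s(H^i)$ with $H^i\in\mathcal P$ and $\limsup F(H^i)\le1$. Lemma 2.3(a) gives $f(T)\le1$ for every good $T\le S$.

Next, $F(D^2u)\ge1$ almost everywhere. Mollify $u$ at scale $\eta$ and add $\eta|x|^2$. By concavity, the resulting smooth functions have Hessians in $\{H\in\mathcal P:F(H)\ge1\}$. Their envelopes converge to $w$. Touching from above shows that $S\ge S'$ for some $S'$ in the closure of $s(\{F\ge1\})$. Lemma 2.3(a) gives $f(T)\ge1$ for every good $T\ge S$. Thus $S\in\Sigma(F)$.

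**Proof of Theorems A and B.** After subtracting a linear function and rotating, $u$ depends only on $x'\in\mathbb R^m$, and the domain of its Legendre transform in $\mathbb R^m$ has nonempty interior. Since $F(D^2u)\ge1$ almost everywhere, $\operatorname{diag}(I_m,0)\in\Gamma$.

The restricted operator $H\mapsto F(\operatorname{diag}(H,0))$ is of the same type. For a quotient, $m\ge k$ and it is the same quotient. For a Gårding–Dirichlet polynomial, we use that $P$ is hyperbolic in every direction of $\Gamma$ and that $DP>0$ on $\Gamma$. So $u$ is a complete solution on $\mathbb R^m$, and Theorem 4.1 shows that it is quadratic.

For the converse in Theorem B, note that $DP(I)\ge0$ always. Suppose $DP(I)[e]=0$ with $e\ne0$. In the factorisation $P(I+t\,ee^T)=P(I)\prod(1+t\mu_i)$, the $\mu_i$ are nonnegative and sum to zero. So they all vanish. Then
$$\tfrac12P(I)^{-1/k}|x|^2+\langle e,x\rangle^4$$
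is a nonquadratic convex entire solution. ∎

**Proof of Theorem C.** Every normalised sequence is flat. Otherwise Proposition 4.3 gives a limit to which Theorem 4.1 applies. That limit is quadratic, and Lemma 3.3(a) shows that the sequence is flat after all.

Restrict $u$ to a closed ball $\overline B$ in its domain. Take $x_0\in B$ and $p_0\in\partial u(x_0)$, and move $(x_0,p_0)$ to the origin, with $u(0)=0$. By strict convexity, $u\ge c>0$ on $\partial B$. So $u_h$ is a solution on $\{u_h<c/h\}$, and any $h_j\to0$ gives a normalised sequence. This sequence is flat, so the origin is regular.

Thus every $y$ with $\pi(y)\in B$ is regular. The fibres of $\pi$ through these points are compact. The fibres of $Dw$ through them are single points, by strict convexity. Since $F$ is both concave and inverse concave, Lemma 3.2 gives $0<D^2w<I$ there. Hence $u\in C^{2,\alpha}_{\rm loc}(B)$ and $D^2u>0$. Schauder theory gives smoothness. ∎

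**Remark.** For $k-l\le2$, the theorem of [16] allows semiconvex solutions, and interior Hessian estimates for convex solutions hold without strict convexity [15]. We do not address semiconvex solutions of (1.1) when $k-l\ge3$.
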